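\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Nearly Optimal Additive Spanners for Many Vertex Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An additive spanner is $f$-vertex fault-tolerant ($f$-VFT) if it keeps its guarantee after any $f$ vertices are deleted from both the graph and the spanner. For $f$ \emph{edge} faults, additive stretch $O(f)$ is possible with $O(fn^{4/3})$ edges \cite{BCPS15}. No comparable result has been published for vertex faults: the sparsest constructions have about $n^{3/2}$ edges for one fault, and their size bounds become trivial at $f=\log\log n$.

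We give a deterministic polynomial time algorithm that, for every $f$, builds an $f$-VFT spanner with additive stretch $O(f\log^4 n)$ and size
\[
\tO\left(n^{4/3}/f^{1/3}+fn\right).
\]
It also applies to weighted graphs, where the stretch is multiplied by the heaviest edge weight on the surviving shortest path.

We then show that both parameters are nearly optimal. Stretch $f\cdot n^{o(1)}$ requires $\Omega(n^{4/3-o(1)}/f^{1/3}+fn)$ edges, and stretch a logarithmic factor below $f$ requires $\Omega(n^2/f)$ edges. All of these bounds hold for edge faults too. Finally, we make any near-additive spanner $f$-VFT, multiplying its additive term by $\tO(f)$ and increasing its size from $m$ to $\tO(m+fn)$.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices. For $F\subseteq V$, write $G\sm F$ for the graph that remains when $F$ is deleted. A subgraph $H$ is an \emph{$f$-VFT $(\alpha,\beta)$-spanner} of $G$ if, for all $F\subseteq V$ with $|F|\le f$ and all $u,v\notin F$,
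\[
d_{H\sm F}(u,v)\le \alpha\cdot d_{G\sm F}(u,v)+\beta .
\]
When $\alpha=1$ we call $H$ an $f$-VFT $+\beta$ spanner. Edge fault-tolerant spanners are defined in the same way, with $F\subseteq E$.

Without faults, unweighted graphs have $+2$ spanners of size $O(n^{3/2})$ \cite{ACIM99,EP04} and $+6$ spanners of size $O(n^{4/3})$ \cite{BKMP10,Knu14}. The exponent $4/3$ cannot be lowered even for stretch $+n^{o(1)}$ \cite{AB17}. For weighted graphs, \cite{EGN23} obtained a $+(6+\eps)W$ spanner of size $O(n^{4/3}/\eps)$, where $W$ is the heaviest weight on the path being approximated, improving on \cite{ABSKS20}.

Under faults, the multiplicative case $\beta=0$ is well understood. A line of work starting with \cite{CLPR10} led to $f$-VFT $(2k-1,0)$-spanners of size $O(f^{1-1/k}n^{1+1/k})$ \cite{BP19}. For additive stretch and edge faults, Braunschvig et al.\ \cite{BCPS15} proved that the union of an ordinary additive spanner and a fault-tolerant multiplicative one has stretch $+O(f)$ and size $O(fn^{4/3})$. Stretch $\Omega(f)$ is necessary for any strongly subquadratic size \cite{BGPV17}.

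Additive spanners for vertex faults were left open in \cite{BCPS15}, and progress on them has been slower. For one fault, \cite{Par14} gave a $+2$ spanner of size $\tO(n^{5/3})$ and a $+6$ spanner of size $\tO(n^{3/2})$.\footnote{We use $\tO(\cdot)$ to suppress factors polylogarithmic in $n$. Logarithms are to base 2.} The latter was improved in \cite{BGGLP15} to stretch $+4$ and size $O(n^{3/2}\sqrt{\log n})$. For more faults, \cite{BGPV17} gave a $+2$ spanner with roughly $n^{2-1/(2^f+1)}$ edges, which says nothing once $f\ge\log\log n$. For general $(\alpha,\beta)$-spanners, the standard sampling technique has a size overhead exponential in $\min\{f,\beta/\alpha\}$. Recently \cite{PPT26} achieved an overhead polynomial in $f$ for multiplicative stretch $O(k^{\eps})$ at size about $n^{1+1/k}$, and asked for fault-tolerant versions of near-additive spanners.

\paragraph{Our results.}
We determine, for every $f$ and up to $n^{o(1)}$ factors, the size of $f$-VFT spanners with additive stretch $\tO(f)$. Our main result (Theorem~\ref{thm:main}) is a deterministic polynomial time construction of an $f$-VFT $+O(f\log^4 n)$ spanner of size
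\[
O\left(\frac{n^{4/3}\log n}{f^{1/3}}+fn\log n\right).
\]
The first term decreases with $f$ because the permitted stretch grows with $f$. For example, $n^{1/4}$ vertex faults can be tolerated with stretch $+\tO(n^{1/4})$ and $\tO(n^{5/4})$ edges. The construction also tolerates edge faults. For polynomially growing $f$ it is polynomially sparser than the spanner of \cite{BCPS15}, at a polylogarithmic cost in the stretch. In graphs with weights in $[1,W_{\max}]$ the stretch is $+O(f\log^4 n)W$, and the first $\log n$ in the size becomes $\log(nW_{\max})$.

Theorem~\ref{thm:lower} gives the matching lower bounds. For every $\eps>0$ there is $\delta>0$ such that stretch $+fn^{\delta}$ requires $\Omega(n^{4/3-\eps}/f^{1/3}+fn)$ edges. Moreover, stretch $+f/(4\lceil\log n\rceil)$ requires $\Omega(n^2/f)$ edges. So for $f\le n^{1/2-\Omega(1)}$, the optimal size drops by a polynomial factor within a polylogarithmic window around $\beta=f$. We do not locate the drop inside this window. In particular, our stretch is polylogarithmic rather than constant when $f$ is constant.

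Lastly, Theorem~\ref{thm:near} turns $(1+\eps,\beta)$-spanners of size $m$ into $f$-VFT $(1+\eps,O(f\beta\log^4n))$-spanners of size $\tO(m+fn)$. This gives fault-tolerant versions of the spanners of \cite{EP04,TZ23} with no exponential overhead. Unlike in \cite{PPT26}, the additive term here grows with $f$.

\paragraph{Overview of our construction and analysis.}
After $f$ edge faults, a shortest path consists of $O(f)$ original shortest paths. This fails already for one vertex fault. If the failed vertex was adjacent to all others, then no path with more than two edges was shortest before the failure. We show that a similar statement becomes true if $G$ is replaced by polylogarithmically many induced subgraphs, chosen before the faults are known. Every shortest path in $G\sm F$ splits into $\tO(f)$ blocks, each of which is either very short or lies in one of the subgraphs and is far from all faults there. For a block of the second kind, an ordinary spanner of that subgraph supplies a route that avoids $F$.

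The subgraphs come from a hierarchy in which high-degree vertices of tree covers are deleted. This idea is due to Duan and Pettie \cite{DP10} and to Duan, Gu and Ren \cite{DGR21}, who used it for connectivity and distance oracles; see also \cite{Lon26} for an approach through length-constrained expanders. In \cite{DGR21} the degree threshold is polynomial in $f$, and polynomially many hierarchies are kept. We instead accumulate degrees over $2f$ rounds. This leaves one hierarchy per distance scale, and makes the loss linear in $f$.

The factor $f^{1/3}$ comes from the greedy method of \cite{EGN23}, which extends that of \cite{Knu14}. There, one starts from the $t$ lightest edges at each vertex, and adds shortest paths in the order of their heaviest weight. Each new edge is charged to $\Omega(t^2)$ pairs of neighbors of the path, and the ordering ensures that a pair is charged $O(1)$ times. We observe that the charged pairs are not much farther apart than the endpoints of the path. Now, well-separated blocks of one shortest path have disjoint surrounding balls, so at each scale all but $O(f)$ of these balls have at most $n/f$ vertices. Hence the greedy algorithm only needs to serve paths for which $n^2/f$ pairs in total can be charged, and it is enough to take $t=(n/f)^{1/3}$.

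The lower bound puts about $f$ copies of the graph of \cite{AB17} in series, and uses the faults to select a hard pair in each copy. Placing gadgets in series in this way follows \cite{BGPV17}.

\subsection{Organization}
Section~\ref{sec:prel} collects notation and known tools. Section~\ref{sec:local} analyzes the greedy spanner for nearby vertices, and Section~\ref{sec:hubs} constructs one level of the hierarchy. We combine them in Section~\ref{sec:main}. The lower bounds are proved in Section~\ref{sec:lower}, and near-additive spanners are treated in Section~\ref{sec:near}.

\section{Preliminaries}\label{sec:prel}

Throughout, $G=(V,E,w)$ is a simple undirected graph with $n\ge2$ vertices and weights in $[1,W_{\max}]$, $1\le f\le n$ is an integer, and $\lambda=\lceil\log n\rceil$. We write $w(P)$ for the length of a path $P$, and $P[x,y]$ for its subpath between $x$ and $y$. The ball $B_G(u,\rho)$ is the set of vertices at distance at most $\rho$ from $u$. We say that $H$ is an $f$-VFT $+\beta W$ spanner if, for every $F\subseteq V$ with $|F|\le f$ and every shortest path $P$ in $G\sm F$, with endpoints $u,v$ and heaviest edge weight $W$,
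\[
d_{H\sm F}(u,v)\le w(P)+\beta W.
\]

The \emph{$t$-light initialization} of $G$ consists of the $t$ lightest edges at every vertex, with ties broken arbitrarily; a vertex of smaller degree contributes all its edges. Let $N(x)$ be the set of other endpoints of the edges chosen by $x$. If an edge $e$ incident on $x$ is not in the initialization, then $|N(x)|=t$, and every edge chosen by $x$ has weight at most $w(e)$. The next lemma is from \cite{ABSKS20}. We prove it in the form that we use.

\begin{lemma}[\cite{ABSKS20}]\label{lem:nbrs}
Let $H$ contain the $t$-light initialization of $G$, and let $P$ be a shortest path in $G$ with $\ell\ge1$ edges missing from $H$. Then the union of the sets $N(x)$, over all endpoints $x$ of these missing edges, has at least $t\ell/7$ vertices.
\end{lemma}
\begin{proof}
Let $e_1,\dots,e_\ell$ be the missing edges in their order on $P$, and let $x_i$ be the first endpoint of $e_i$. Reversing $P$ if needed, we may assume that $I=\{i\ge2: w(e_i)\le w(e_{i-1})\}$ has at least $(\ell-1)/2$ elements. Suppose that $b\in N(x_j)\cap N(x_i)$ for some $i\in I$ and $j\le i-3$. Then
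\[
w(P[x_j,x_i])\ge w(e_j)+w(e_{i-2})+w(e_{i-1})>w(e_j)+w(e_i)\ge w(x_j,b)+w(b,x_i),
\]
which is impossible for a shortest path. So each vertex belongs to $N(x_i)$ for at most three indices $i\in I$. The union therefore has size at least $\max\{t,\,t(\ell-1)/6\}\ge t\ell/7$.
\end{proof}

We use two further results as black boxes, both with their stretch parameter set to $\lambda$.

\begin{lemma}[\cite{DR20}]\label{lem:mult}
Every weighted graph has an $f$-VFT $(2\lambda-1,0)$-spanner of size $O(fn\log n)$, and one can be found in deterministic polynomial time.
\end{lemma}

\begin{lemma}[\cite{AP90}]\label{lem:cover}
There is an integer $\omega=O(\log n)$ with the following property. Given a weighted graph with at most $n$ vertices and $\rho>0$, one can find in deterministic polynomial time a family of trees in the graph, called a \emph{$\rho$-tree cover}, such that:
\begin{enumerate}
\item For every ball of radius $\rho$, some tree contains all of its vertices.
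\item Every tree has weighted diameter at most $\omega\rho$.
\item Every vertex belongs to at most $\omega$ trees.
\end{enumerate}
\end{lemma}

\section{A $+8W$ spanner for nearby vertices}\label{sec:local}

There are no faults in this section. Fix a real number $k\ge1$. An ordered pair $(u,v)$ of distinct connected vertices is \emph{$k$-local} if
\[
|B_G(u,5d_G(u,v))|\le k.
\]
Let $P_{u,v}$ be a shortest $u$--$v$ path whose heaviest edge is as light as possible, and let $W_{u,v}$ be the weight of that edge. Such a path can be found by trying all edge weights as thresholds.

\paragraph{Construction.}
Put $t=\lceil k^{1/3}\rceil$, and let $H$ be the $t$-light initialization of $G$. Scan the $k$-local pairs in nondecreasing order of $W_{u,v}$, and add $P_{u,v}$ to $H$ whenever
\begin{equation}\label{eq:buy}
d_H(u,v)>d_G(u,v)+8W_{u,v}.
\end{equation}

\paragraph{Analysis.}
We follow the charging argument of \cite{EGN23}. The additional point is the third item below, which limits the set of pairs that can be charged.

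\begin{lemma}\label{lem:charge}
Suppose that adding $P=P_{u,v}$ changes the spanner from $H_0$ to $H_1$ and contributes $\ell$ new edges. Let $W=W_{u,v}$. Then at least $t^2\ell/7$ ordered pairs $(b,a)$ satisfy all of the following.
\begin{enumerate}
\item $d_{H_1}(b,a)\le d_G(b,a)+4W$.
\item $d_{H_1}(b,a)\le d_{H_0}(b,a)-W$.
\item $|B_G(b,d_G(b,a))|\le k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y$ and $z$ be the first and last vertices of $P$ that are incident on a new edge of $P$. By Lemma~\ref{lem:nbrs}, there are at least $t\ell/7$ vertices $b$ such that $b\in N(x)$ for an endpoint $x$ of a new edge. Fix such $b$ and $x$, and note that $x\in P[y,z]$. The edges joining $x,y,z$ to $N(x),N(y),N(z)$, respectively, are in $H_0$ and have weight at most $W$.

For every $a\in N(y)$,
\begin{equation}\label{eq:setoff}
d_{H_1}(b,a)\le d_G(x,y)+2W\le d_G(b,a)+4W,
\end{equation}
and the same holds with $z$ in place of $y$. So the first item holds for all $a\in N(y)\cup N(z)$. Since $W\le w(P)$, these vertices also satisfy $d_G(b,a)\le 3w(P)$, and we have $d_G(u,b)\le2w(P)$. Thus $B_G(b,d_G(b,a))\subseteq B_G(u,5w(P))$, and the third item follows because $(u,v)$ is $k$-local.

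Suppose that the second item fails both for some $a\in N(y)$ and for some $a'\in N(z)$. By \eqref{eq:setoff},
\[
d_{H_0}(b,a)<d_G(x,y)+3W\qquad\text{and}\qquad d_{H_0}(b,a')<d_G(x,z)+3W.
\]
Going from $y$ to $z$ through $a$, $b$ and $a'$ shows that $d_{H_0}(y,z)<d_G(y,z)+8W$. The rest of $P$ is in $H_0$, so this contradicts \eqref{eq:buy}. Hence, for each $b$, the second item holds for all $t$ vertices of $N(y)$ or for all $t$ vertices of $N(z)$.
\end{proof}

\begin{theorem}\label{thm:local}
Given a weighted graph $G$ with at most $n$ vertices and $k\ge1$, one can find in deterministic polynomial time a subgraph $H$ of size $O(nk^{1/3})$ such that $d_H(u,v)\le d_G(u,v)+8W_{u,v}$ for every $k$-local pair $(u,v)$.
\end{theorem}
\begin{proof}
The stretch is guaranteed by \eqref{eq:buy}. For the size, charge each added path to the pairs given by Lemma~\ref{lem:charge}.

Suppose that $(b,a)$ is first charged by a path with heaviest weight $W$. At that point $d_H(b,a)$ exceeds $d_G(b,a)$ by at most $4W$. By the order of the scan, each later charge lowers $d_H(b,a)$ by at least $W$. So the pair is charged at most five times.

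For a fixed $b$, at most $k$ vertices $a$ satisfy the third item, since all of them lie in the ball defined by the farthest one. There are thus at most $5nk$ charges in total, and the paths contribute at most $35nk/t^2=O(nk^{1/3})$ edges. The initialization has at most $nt$ edges.
\end{proof}

\section{Removing the hubs}\label{sec:hubs}

Fix a set $T\subseteq V$ of \emph{terminals} and a radius $\rho>0$. A failed vertex is dangerous when it is close to many terminals that are far from each other after the failure. We find a small set $X$, not necessarily contained in $T$, whose removal rules this out for all fault sets at once.

\paragraph{Construction.}
Start with $X=\emptyset$, and give every vertex \emph{load} $0$. For $j=1,\dots,2f$, perform the following round.
\begin{enumerate}
\item Compute a $\rho$-tree cover of $G\sm X$. Discard the trees without terminals, and prune every other tree to the minimal subtree that contains all its terminals.
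\item For each vertex $v$, let $e_j(v)=\sum_\tau\max\{\deg_\tau(v)-2,0\}$, where $\tau$ ranges over the pruned trees containing $v$. Add $e_j(v)$ to the load of $v$.
\item Add to $X$ every vertex whose load is at least $4f\omega$.
\end{enumerate}

\paragraph{Analysis.}
The load measures how much branching a vertex has performed so far. We show that, for any fault set, there is a round in which the faults performed little branching in total.

\begin{lemma}\label{lem:hubs}
The final set $X$ satisfies $|X|\le|T|/2$. Moreover, for every $F\subseteq V$ with $|F|\le f$, the set
\[
Y=\{y\in T\sm(X\cup F)~:~d_{G\sm X}(y,F\sm X)\le\rho\}
\]
can be partitioned into at most $6f\omega$ groups, so that $d_{G\sm F}(y,y')\le\omega\rho$ for any $y,y'$ in the same group.
\end{lemma}
\begin{proof}
In any tree, the sum of $\max\{\deg(v)-2,0\}$ is at most the number of leaves. The leaves of a pruned tree are terminals, and each terminal is in at most $\omega$ trees. So each round adds at most $\omega|T|$ to the total load, and $|X|\le 2f\omega|T|/(4f\omega)=|T|/2$.

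Fix $F$, and call a round \emph{quiet} if no vertex of $F$ enters $X$ in it. At least $f$ rounds are quiet. A vertex $v\in F$ receives total load less than $4f\omega$ in the quiet rounds. Indeed, its load stays below this threshold in all rounds before the one in which it enters $X$ (if there is one), and it is in no tree after that round. By averaging, some quiet round $j$ has
\begin{equation}\label{eq:quiet}
\sum_{v\in F}e_j(v)\le\frac{|F|\cdot4f\omega}{f}\le4f\omega .
\end{equation}

Let $X'\subseteq X$ be the set of vertices removed before round $j$. For each $v\in F\sm X$, choose a tree of round $j$ that contained $B_{G\sm X'}(v,\rho)$ before pruning. Since $G\sm X$ is a subgraph of $G\sm X'$, and pruning keeps all terminals, every $y\in Y$ belongs to the pruned version of a chosen tree.

Deleting $F$ from a pruned tree $\tau$ leaves at most
\[
1+\sum_{v\in F\cap V(\tau)}\big(1+\max\{\deg_\tau(v)-2,0\}\big)
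\]
components. At most $f$ distinct trees were chosen, and each fault is in at most $\omega$ of them. By \eqref{eq:quiet}, they break into at most $f+f\omega+4f\omega\le6f\omega$ components altogether. Each component is a tree in $G\sm F$ of diameter at most $\omega\rho$. Assigning every $y\in Y$ to one component that contains it gives the groups.
\end{proof}

\section{An $f$-VFT $+\tO(f)W$ spanner of size $\tO(n^{4/3}/f^{1/3}+fn)$}\label{sec:main}

The construction has a parameter $h\ge f$ that trades stretch for size. The main case is $h=f$. Set $k=n/(h\lambda^3)$.

\paragraph{Construction.}
A \emph{scale} is a power of two $L$ with $1\le L\le2nW_{\max}$. For each scale $L$, let $T_{L,0}=V$. For $i=0,\dots,\lambda$, let $T_{L,i+1}$ be the set $X$ obtained by applying Lemma~\ref{lem:hubs} to the whole graph $G$, with terminals $T_{L,i}$ and radius $\rho=12L$. Each set is at most half as large as the previous one, so $T_{L,\lambda+1}=\emptyset$. Define
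\[
G_{L,i}=G\sm T_{L,i+1}\qquad(0\le i\le\lambda).
\]
Let $H_{L,i}$ be the subgraph of $G_{L,i}$ given by Theorem~\ref{thm:local} with parameter $k$; if $k<1$, it has no edges. Let $M$ be the spanner of $G$ from Lemma~\ref{lem:mult}. The output is
\[
H=M\cup\bigcup_{L,i}H_{L,i}.
\]

\paragraph{Analysis.}
Fix a set $F$ of at most $f$ vertices, and a shortest path $P$ in $G\sm F$ from $u$ to $v$, of length $D>0$. Let $W\le W_{\max}$ be any upper bound on the edge weights of $P$. The \emph{position} of a vertex $x\in P$ is $w(P[u,x])$. The distance in $G\sm F$ between two vertices of $P$ equals the difference of their positions. For $s\ge0$, let $\pi(s)$ be the last vertex of $P$ with position at most $s$.

For a scale $L\ge W$ and an integer $q\ge0$ with $qL<D$, define the \emph{block}
\[
R_{L,q}=P\big[\pi(qL),\pi((q+1)L)\big].
\]
Its first vertex has position in $((q-1)L,qL]$, and all its vertices have positions in $((q-1)L,(q+1)L]$. In particular its length is at most $2L$. The blocks of scale $L$ partition the edges of $P$. If $L/2\ge W$, each of them is the union of at most two blocks of scale $L/2$.

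The \emph{level} of a block $R$ of scale $L$ is the largest $i$ such that $R$ meets $T_{L,i}$. Thus $R$ is contained in $G_{L,i}$. Fix a vertex $y_R$ of $R$ that is in $T_{L,i}$, and let $x_R$ be the first vertex of $R$. We call $R$
\begin{itemize}
\item \emph{exposed}, if $d_{G_{L,i}}(y_R,F\sm T_{L,i+1})\le12L$;
\item \emph{crowded}, if $|B_{G\sm F}(x_R,10L)|>k$;
\item \emph{good}, if it is neither exposed nor crowded.
\end{itemize}

\begin{lemma}\label{lem:good}
Let $R$ be a block of scale $L$ and level $i$, from $x_R$ to $z$.
\begin{enumerate}
\item If $R$ is not exposed, then every path in $G_{L,i}$ that starts at $x_R$ and has length at most $10L$ avoids $F$.
\item If $R$ is good, then $d_{H\sm F}(x_R,z)\le w(R)+8W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $R$ is in $G_{L,i}$ and has length at most $2L$, every vertex on a path as in the first item is within distance $12L$ of $y_R$ in $G_{L,i}$. This proves the first item.

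Now let $R$ be good; in particular $k\ge1$. By the first item, an $x_R$--$z$ path in $G_{L,i}$ that is shorter than $R$ would avoid $F$. No such path exists, so $R$ is a shortest path in $G_{L,i}$. The first item also gives
\[
B_{G_{L,i}}(x_R,5w(R))\subseteq B_{G\sm F}(x_R,10L),
\]
so $(x_R,z)$ is $k$-local in $G_{L,i}$. By Theorem~\ref{thm:local}, $H_{L,i}$ contains an $x_R$--$z$ path of length at most $w(R)+8W\le10L$. Using the first item once more, this path avoids $F$.
\end{proof}

\begin{lemma}\label{lem:bad}
At each scale $L\ge W$ there are $O(f\lambda^3)$ exposed blocks and $O(h\lambda^3)$ crowded blocks.
\end{lemma}
\begin{proof}
Fix a level $i$. The vertices $y_R$ of the exposed blocks of this level belong to the set $Y$ of Lemma~\ref{lem:hubs}, for $T=T_{L,i}$ and $X=T_{L,i+1}$. So they fall into at most $6f\omega$ groups, each of diameter at most $12\omega L$ in $G\sm F$. The positions of these vertices in one group lie in an interval of length $12\omega L$, and only $O(\omega)$ blocks have a vertex in such an interval. This gives $O(f\omega^2)$ exposed blocks per level, and there are $\lambda+1$ levels.

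If $|q-q'|\ge22$, then the first vertices of $R_{L,q}$ and $R_{L,q'}$ are at distance more than $20L$ in $G\sm F$. Their balls of radius $10L$ in $G\sm F$ are therefore disjoint. So each residue class of $q$ modulo $22$ contains at most $n/k=h\lambda^3$ crowded blocks.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex undirected graph with weights in $[1,W_{\max}]$, and let $1\le f\le h$. There is a deterministic polynomial time algorithm that finds an $f$-VFT $+O(h\log^4n)W$ spanner of $G$ of size
\[
O\left(\frac{n^{4/3}\log(nW_{\max})}{h^{1/3}}+fn\log n\right).
\]
\end{theorem}
\begin{proof}
There are $O(\lambda\log(nW_{\max}))$ graphs $H_{L,i}$, each with $O(nk^{1/3})=O(n^{4/3}/(h^{1/3}\lambda))$ edges. Adding $M$ gives the stated size. Every step takes deterministic polynomial time.

For the stretch, take $F$, $P$ and $W$ as above. Let $L_0$ be the least power of two that is at least $W$, and let $L_1$ be the least power of two that is at least $\max\{L_0,D\}$. Since $D\le nW$, we have $L_1\le2^\lambda L_0$ and $L_1\le 2nW$. So both are scales, and the range $[L_0,L_1]$ contains at most $\lambda+1$ scales.

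Begin with $P$, which is the only block of scale $L_1$. As long as the current partition has a block of scale larger than $L_0$ that is not good, replace it by its at most two blocks of the next smaller scale. By Lemma~\ref{lem:bad} there are $O(h\lambda^4)$ replacements, so the final partition has $O(h\lambda^4)$ blocks.

By Lemma~\ref{lem:good}, each good block in the partition can be traversed in $H\sm F$ with additive stretch $8W$. The other blocks have scale $L_0$, so there are $O(h\lambda^3)$ of them, each of length at most $2L_0<4W$. The endpoints of such a block are joined in $M\sm F$ by a path of length at most $8\lambda W$. Concatenating these routes gives
\[
d_{H\sm F}(u,v)\le D+O(h\lambda^4)\cdot8W+O(h\lambda^3)\cdot8\lambda W=D+O(h\log^4n)W.\qedhere
\]
\end{proof}

If stretch $+O(h\log^4n)W_{\max}$ suffices, we may always take $W=W_{\max}$. Then only the $O(\log n)$ scales $L\ge W_{\max}$ are needed, and the size no longer depends on the weights.

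\paragraph{Edge faults.}
Theorem~\ref{thm:main} also holds when $F$ consists of at most $f$ vertices and edges. Run the construction with $2f$ and $2h$ in place of $f$ and $h$. Let $\tilde F$ contain the failed vertices and both endpoints of every failed edge, and define exposed blocks using $\tilde F$. A path that avoids $\tilde F$ avoids $F$, so Lemma~\ref{lem:good} is unchanged. In Lemma~\ref{lem:bad}, the groups for $\tilde F$ have small diameter in $G\sm\tilde F$, and hence in $G\sm F$. The terminals that belong to $\tilde F$ form at most $2f$ more singleton groups.

It remains to check the use of $M$. For an edge $\{x,y\}$ of $P$, every failed edge has an endpoint outside $\{x,y\}$. Treat one such endpoint per failed edge as a failed vertex. The short $x$--$y$ path that $M$ then provides avoids all of $F$.

\section{Lower bounds}\label{sec:lower}

All graphs in this section are unweighted. An \emph{$(N,m,\ell)$-gadget} is a graph $\Gamma$ with at most $N$ vertices and the following properties.
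\begin{enumerate}
\item The vertices have \emph{heights} $0,\dots,D$, and every edge joins consecutive heights. There are at most $N/\ell$ vertices of height $0$, called \emph{sources}, and at most $N/\ell$ vertices of height $D$, called \emph{targets}.
\item There is a set of source--target pairs, called \emph{demands}, each at distance $D$ in $\Gamma$. In every subgraph with fewer than $m$ edges, some demand is at distance at least $D+2\ell$.
\end{enumerate}
For example, a complete bipartite graph is an $(N,\lfloor N/2\rfloor^2,1)$-gadget with $D=1$. Our second gadget is the construction of Abboud and Bodwin \cite{AB17}. We include a proof because we need the properties above, and not only their final theorem.

\begin{lemma}[after \cite{AB17}]\label{lem:gadget}
For every $\eps>0$ there is $\gamma>0$ such that, for all large $N$, there is an $(N,m,\ell)$-gadget with $m=\Omega(N^{4/3-\eps})$ and $\ell=\Omega(N^{\gamma})$.
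\end{lemma}
\begin{proof}
Let $p,\ell\ge2$ be integers, and put $r=\ell^p$ and $U=\Z_{\ell r}^p$. By the pigeonhole principle, there is a set $S\subseteq\{1,\dots,r\}^p$ of at least $r^{p-2}/p$ vectors with the same Euclidean norm. If $s_1,\dots,s_\ell,s\in S$ and $s_1+\dots+s_\ell=\ell s$ in $U$, then the equation also holds over the integers, since all coordinates on both sides are in $[\ell,\ell r]$. By strict convexity of the Euclidean ball, every $s_j$ equals $s$.

Take layers $0,\dots,2\ell$ of \emph{nodes}, each layer a copy of $U\times U$. For each $s\in S$, link the node $(x,y)$ of layer $i<2\ell$ to a node of layer $i+1$: to $(x+s,y)$ if $i$ is even, and to $(x,y+s)$ if $i$ is odd. To form $\Gamma$, replace every link by a path of length $\ell$. Then split each node of layers $1,\dots,2\ell-1$ into one \emph{port} per incident link, and join each of its incoming ports to each of its outgoing ports by an edge. The sources and targets are the nodes of the first and last layers, and $D=2\ell^2+2\ell-1$.

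For $x,y\in U$ and $s,s'\in S$, make a demand from $(x,y)$ to $(x+\ell s,y+\ell s')$. Its \emph{route} adds $s$ and $s'$ alternately. The route has length $D$ and uses $2\ell-1$ port edges. A port edge determines its node and both $s$ and $s'$, so different routes use disjoint sets of port edges. Let $m=|U|^2|S|^2$ be the number of routes. A subgraph with fewer than $m$ edges contains no port edge of some route.

Suppose that this subgraph has a simple path of length less than $D+2\ell$ for the corresponding demand. Such a path makes fewer than $\ell$ steps that decrease the height, so it traverses no link backwards. By the property of $S$, it uses exactly the links of the route. It must then make a backward step inside each of the $2\ell-1\ge\ell$ intermediate nodes, a contradiction.

There are $2\ell|U|^2|S|$ links, and they contain all vertices. So $\Gamma$ has at most $4\ell^2|U|^2r^p=4\ell^{3p^2+2p+2}$ vertices, while $m\ge\ell^{4p^2-2p}/p^2$. Choose a constant $p$ with $\frac{4p^2-2p}{3p^2+2p+2}\ge\frac43-\eps$, and set $\gamma=1/(3p^2+2p+2)$ and $\ell=\lfloor(N/4)^\gamma\rfloor$. The number of sources, and of targets, is $|U|^2\le N/\ell$.
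\end{proof}

\begin{lemma}\label{lem:chain}
Suppose that an $(N,m,\ell)$-gadget exists. Let $g$ be a positive integer with $g=1$ or $2g\lceil\log N\rceil\le f$. Then there is a graph with at most $11gN$ vertices in which every $f$-VFT $+g\ell$ spanner has at least $gm/2$ edges.
\end{lemma}
\begin{proof}
For $g=1$, take the gadget $\Gamma$ itself, with no faults. Otherwise, take a complete binary tree of the least depth that has as many leaves as there are sources, or more. Join each source to its own leaf by a path of length $\ell$. Attach a second tree to the targets in the same way. Each tree with its paths adds at most $5N$ vertices. Put $g$ copies of this graph in series, by identifying the root of the target tree in each copy with the root of the source tree in the next.

Let $H$ be a subgraph with fewer than $gm/2$ edges. In more than $g/2$ copies, $H$ has fewer than $m$ edges of $\Gamma$. In each of these copies choose a demand that is at distance at least $D+2\ell$ in $H\cap\Gamma$. In the other copies choose any demand. In each tree, consider the path from the root to the leaf of the chosen source or target, and fail the sibling of every non-root vertex on it. This fails at most $2g\lceil\log N\rceil\le f$ vertices.

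A surviving simple path between the two roots of a copy must begin with the unique route to the chosen source, and end with the unique route from the chosen target. In the whole graph, the part in between can have length $D$. In $H$, in more than $g/2$ copies, it has length at least $D+2\ell$. This is immediate if it stays inside $\Gamma$. If it leaves $\Gamma$, then each excursion uses at least $2\ell$ edges and returns to the height at which it left, so at least $D$ edges are still needed inside $\Gamma$.

The roots shared by consecutive copies are cut vertices, so these losses add up. The additive stretch between the first and last roots is more than $g\ell$.
\end{proof}

\begin{theorem}\label{thm:lower}
For every $\eps>0$ there is $\delta>0$ such that the following hold for all large $n$ and all $1\le f\le n/2$.
\begin{enumerate}
\item For some $n$-vertex graph, every $f$-VFT $+fn^\delta$ spanner has $\Omega(n^{4/3-\eps}/f^{1/3}+fn)$ edges.
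\item For some $n$-vertex graph, every $f$-VFT $+f/(4\lambda)$ spanner has $\Omega(n^2/f)$ edges.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $g=\max\{1,\lfloor f/(2\lambda)\rfloor\}$ and $N=\lfloor n/(11g)\rfloor$, so that $f/(4\lambda)\le g\le f$. We apply Lemma~\ref{lem:chain} with these values, and pad the resulting graph with isolated vertices. The complete bipartite gadget shows that stretch $+g$ requires $\Omega(gN^2)=\Omega(n^2/f)$ edges. This is the second item.

For the first item, it is enough to prove each of the two terms separately. In $K_{f+1,n-f-1}$, every edge $\{x,y\}$ is needed for any finite stretch. Indeed, if $x$ is on the side of size $f+1$ and the rest of that side fails, then $\{x,y\}$ is the only edge left at $y$. This gives $\Omega(fn)$, which is the larger term when $f\ge n^{1/4}$.

If $f<n^{1/4}$, then $N=\Omega(n^{3/4})$, and we use the gadget of Lemma~\ref{lem:gadget}. With $\delta=\gamma/2$ and $n$ large, we have $g\ell\ge fn^\delta$. So stretch $+fn^\delta$ requires
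\[
\Omega\big(g\,(n/g)^{4/3-\eps}\big)=\Omega\big(n^{4/3-\eps}/f^{1/3}\big)
\]
edges.
\end{proof}

The theorem holds for edge faults as well. In Lemma~\ref{lem:chain}, fail the tree edge above each sibling instead of the sibling itself. In $K_{f+1,n-f-1}$, fail the other $f$ edges at $y$.

\section{Near-additive spanners}\label{sec:near}

The graphs $G_{L,i}$ do not depend on the spanner that is later computed in them. This yields a general reduction. Let $G$ be unweighted, and let $1\le\alpha\le2$ and $1\le\beta\le n$.

\paragraph{Construction.}
Define $G_{L,i}$ as in Section~\ref{sec:main}, now for all powers of two $1\le L\le2n\beta$. Let $H$ be the union of $M$ and an ordinary $(\alpha,\beta)$-spanner of each $G_{L,i}$.

\begin{theorem}\label{thm:near}
Suppose that every induced subgraph of $G$ has an $(\alpha,\beta)$-spanner with at most $m$ edges. Then $G$ has an $f$-VFT $(\alpha,O(f\beta\log^4n))$-spanner of size $O(m\log^2n+fn\log n)$. It can be found in polynomial time whenever the ordinary spanners can.
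\end{theorem}
\begin{proof}
There are $O(\log^2n)$ graphs $G_{L,i}$, which gives the size. For the stretch, fix $F$ and a shortest path $P$ in $G\sm F$, and define blocks with $W=\beta$. Partition $P$ as in the proof of Theorem~\ref{thm:main}, but split only the exposed blocks. By the bound on exposed blocks in Lemma~\ref{lem:bad}, the final partition has $O(f\lambda^4)$ blocks, of which $O(f\lambda^3)$ are exposed.

Let $R$ be a block of scale $L$ and level $i$ that is not exposed. The spanner of $G_{L,i}$ joins its endpoints by a path of length at most $\alpha w(R)+\beta\le5L$. This path avoids $F$ by the first item of Lemma~\ref{lem:good}. An exposed block of the final partition has length less than $4\beta$, so $M\sm F$ joins its endpoints by a path of length $O(\lambda\beta)$. Summing over the blocks gives a route of length at most $\alpha w(P)+O(f\beta\lambda^4)$.
\end{proof}

\end{document}
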